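\documentclass[10pt,twoside]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{\noindent{\sc Proof. }}{\hfill$\Box$\par\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\plus}{\boldsymbol{+}}
\newcommand{\ntrois}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Int}{Int}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Relaxation in a pure phase of the planar Ising model:\\
the Huse--Fisher law at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
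\maketitle

\begin{abstract}
We consider the Glauber dynamics of the Ising model on $\Z^2$, without external field, at any
sufficiently low temperature. We prove that the spin autocorrelation in the plus phase lies between
$e^{-C\sqrt t}$ and $Ce^{-c\sqrt t}$, as predicted by Huse and Fisher in 1987. The same bounds hold
for the convergence from the all-plus configuration. We also prove that the spectral gap in a square
of side $L$ with plus boundary condition is of order $1/L$, as conjectured by Bodineau and Martinelli.
\end{abstract}

\section{Introduction}

In the Glauber dynamics of the Ising model, each spin is resampled at rate one from its conditional
law given the others. This dynamics is \emph{attractive}: ordered configurations can be kept ordered
for all times. At high temperature it converges exponentially fast to its only equilibrium state.
At low temperature and zero field there are two pure phases, and the natural question is the speed of
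relaxation \emph{inside} one of them.

Huse and Fisher~\cite{HF} argued that in dimension two this speed is governed by rare droplets of the
opposite phase. A droplet of diameter $L$ has probability about $e^{-cL}$ and lives for a time of
order $L^2$. The spin autocorrelation should therefore decay like $e^{-c\sqrt t}$. In finite volume,
Bodineau and Martinelli~\cite{BM} derived from the same picture the conjecture that the spectral gap
in a square of side $L$ with plus boundary condition is of order $1/L$. Our aim is to prove both
statements at low temperature, with no logarithmic corrections.
\medskip

Upper bounds on the inverse gap have been improved several times. At low temperature,
Martinelli~\cite{Ma} obtained $\exp(L^{1/2+\varepsilon})$, and Martinelli and Toninelli~\cite{MT}
obtained $\exp(L^{\varepsilon})$. Lubetzky, Martinelli, Sly and Toninelli~\cite{LMST} proved
$L^{O(\log L)}$ at every subcritical temperature, which bounds the autocorrelation by
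$\exp(-e^{c\sqrt{\log t}})$. Very recently Ganguly and Gheissari~\cite{GG} proved polynomial mixing.
By the usual comparison, a bound $L^a$ on the inverse gap gives the decay $\exp(-ct^{1/(1+a)})$. The
Huse--Fisher law requires $a=1$. This value cannot be read off a bound on the mixing time, which is
expected to be of order $L^2$. In the other direction, it is shown in~\cite{BM} that the inverse gap
is at least $L$, and that two independent equilibrium configurations, evolving under any coupling,
disagree at the origin with probability at least $e^{-\sqrt t}$. Both statements hold up to
logarithmic corrections, and the second is not a bound on the autocorrelation itself.
\medskip

Our starting point is the passage from spatial to temporal mixing used by Louis~\cite{Louis} for
attractive probabilistic cellular automata, following Holley~\cite{Holley} and Martinelli and
Olivieri~\cite{MO}. The extremal trajectory is coupled with a stationary one. If at time $t$ they
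agree in a box, their future is controlled by the dynamics in that box with extremal boundary
condition. If they do not, one starts again. This gives a quadratic inequality between the
disagreement probabilities at times $t$ and $2t$. Half of this argument survives in a pure phase, as
Gheissari and Sinclair~\cite{GS} have exploited on the torus. In our setting it reduces the upper
bound in the Huse--Fisher law to the conjecture on the gap.

To estimate the gap we use an exact local conservation law (Lemma~\ref{ward}), which plays the role
of the first variation formula for the length of a curve. It bounds the length of the large contours
by the Dirichlet form, whatever their shape. The identity behind it is the linearity of Glauber's
one-dimensional rates~\cite{Glauber}. Conservation laws of this kind belong to the integrable
structure of the model, in the form of a lattice stress tensor~\cite{KC} or of a spin chain commuting
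with the transfer matrix~\cite{Suzuki}. We know of no earlier use of them for the spectral gap.
\medskip

The results are stated in Section~\ref{main}. Section~\ref{sec1} deduces the infinite volume result
(Theorem~\ref{HFlaw}) from the finite volume one (Theorem~\ref{gapthm}), which is proved in
Section~\ref{sec2}.

\section{Main results}\label{main}

Configurations are elements of $\{-1,+1\}^{\Z^2}$, ordered site by site, and $\plus$ is the maximal
one. A function is \emph{monotone} if it is increasing or decreasing for this order. We write $\s^x$
for $\s$ flipped at $x$, and we set $f^x(\s)=f(\s^x)$, $\nabla_xf=f^x-f$ and
$\ntrois f=\sum_x\|\nabla_xf\|_\infty$. The Glauber dynamics at inverse temperature $\beta$ is the
semigroup $(P_t)$ with generator
$$ \mathcal Lf(\s)=\sum_x\frac12\Big(1-\s_x\tanh\Big(\beta\sum_{y:\,|y-x|=1}\s_y\Big)\Big)\nabla_xf(\s). $$

Let $\La_L=\{-L,\dots,L\}^2$. Freezing the spins outside $\La_L$ to $+1$ defines the \emph{finite
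volume dynamics} $(P^L_t)$. It is reversible for the Gibbs measure $\mu_L$ on $\La_L$ with plus
boundary condition, and $\gap(L)$ denotes its spectral gap. The measures $\mu_L$ decrease
stochastically to the \emph{plus phase} $\mu^+$, which is reversible for $(P_t)$. For each of these
measures $\mu$, the Dirichlet form is bounded above and below by constant multiples of
$$ \D_\mu(f)=\sum_x\mu\big[(\nabla_xf)^2\big], $$
where the sum runs over the sites which are not frozen. We refer to~\cite{Liggett} for these facts,
for the order preserving coupling and for the FKG inequality. Put
$$ m=\mu^+(\s_0),\qquad \rho(t)=P_t\s_0(\plus)-m,\qquad A(t)=\Cov_{\mu^+}(\s_0,P_t\s_0). $$
Throughout, $c$ and $C$ are positive constants which depend only on $\beta$ and may change from line
to line. The constants implied by $O(\cdot)$ are absolute.

\begin{thm}\label{HFlaw}
There is $\beta_0<\infty$ such that, for every $\beta\geq\beta_0$ and every $t\geq1$,
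\begin{equation}\label{HFeq}
 e^{-C\sqrt t}\leq A(t)\leq2\rho(t)\leq Ce^{-c\sqrt t}.
\end{equation}
Moreover, for every local function $f$,
$$ \big|P_tf(\plus)-\mu^+(f)\big|+\mu^+\big[|P_tf-\mu^+(f)|\big]\leq C\ntrois f\,e^{-c\sqrt t}. $$
\end{thm}

In the uniqueness region, the bootstrap of~\cite{Holley,MO,Louis} turns a sufficiently fast
polynomial decay into an exponential one. Inside a phase it stops at the exponent $1/2$. The reason
is the following behaviour of the finite volume dynamics.

\begin{thm}\label{gapthm}
For every $\beta\geq\beta_0$ and every $L\geq1$,
$$ \frac cL\leq\gap(L)\leq\frac CL. $$
\end{thm}

By comparison of Dirichlet forms, Theorem~\ref{gapthm} also holds for the Metropolis dynamics, and
for any reversible spin flip rates bounded away from zero and infinity. Both theorems are expected
to hold at all subcritical temperatures. We do not prove this: the conservation law is valid for
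every $\beta$, but our treatment of contours needs $\beta$ large. The exponential decay predicted
in~\cite{HF} in higher dimension is not addressed either.

\section{Proof of Theorem~\ref{HFlaw}}\label{sec1}

Let $\omega^+(t)$ and $\omega(t)$ be the processes started from $\plus$ and from $\mu^+$, coupled in
a translation invariant way so that $\omega(t)\leq\omega^+(t)$. For every site $x$,
\begin{equation}\label{disagree}
 \mathbb P\big(\omega^+_x(t)\neq\omega_x(t)\big)=\rho(t)/2.
\end{equation}
By attractivity $\rho$ is non-increasing and, for every $\s$,
\begin{equation}\label{sandwich}
 P_t\s_0(\s)-m\leq\rho(t),\qquad P_t\s_0(\s)\leq P^L_t\s_0(\s_{\La_L}).
\end{equation}
Besides Theorem~\ref{gapthm} we need the following test function, constructed at the end of
Section~\ref{sec2}.

\begin{prop}\label{test}
Let $\beta\geq\beta_0$. For all large $L$ there is a function $\varphi$ of the spins in $\La_{2L}$,
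with $1\leq\varphi\leq e^{CL}$, such that
$$ \Var_\mu(\varphi)\geq\frac18,\qquad \D_\mu(\varphi)\leq\frac CL\Var_\mu(\varphi) $$
for every $\mu=\mu_{L'}$ with $L'\geq2L$, and hence also for $\mu=\mu^+$.
\end{prop}

\begin{proof}(Upper bounds in Theorem~\ref{HFlaw})\\
By~(\ref{sandwich}), $A(t)=\mu^+[(1+\s_0)(P_t\s_0-m)]\leq2\rho(t)$. We use the two inequalities of
Lemma~\ref{recursion} below. The first one, with $L=\lfloor t^{1/4}\rfloor$, shows that
$r(t)=36\,t\rho(t)$ tends to $0$. The second one, with $L=\lfloor\sqrt t\rfloor$ and
$|\La_L|\leq9t$, gives $c_1>0$ and $t_0$ such that
$$ r(2t)\leq\tfrac12r(t)^2+\tfrac12e^{-c_1\sqrt t}\qquad(t\geq t_0). $$
Increase $t_0$ so that $r(t_0)\leq e^{-1}$, and let $a=\min(t_0^{-1/2},c_1/2)$. If
$r(t)\leq e^{-a\sqrt t}$ for some $t\geq t_0$, then $r(2t)\leq e^{-2a\sqrt t}\leq e^{-a\sqrt{2t}}$.
So $r(t)\leq e^{-a\sqrt t}$ at all times $t=2^jt_0$. As $\rho$ is non-increasing, the last inequality
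in~(\ref{HFeq}) follows. The statement on local functions follows from
$\mathbb E|f(\omega^+(t))-f(\omega(t))|\leq\ntrois f\rho(t)/2$.
\end{proof}

\begin{proof}(Lower bound in Theorem~\ref{HFlaw})\\
Covariances are taken under $\mu^+$. Let $\varphi$ be given by Proposition~\ref{test}. The spectral
theorem and Jensen's inequality give $\Cov(\varphi,P_t\varphi)\geq\frac18e^{-Ct/L}$. We compare
$\varphi$ with the magnetisation, as in~\cite{Newman}. Let
$M=\|\varphi\|_\infty\sum_{x\in\La_{2L}}\s_x$. The functions $M-\varphi$ and $P_t(M+\varphi)$ are
increasing, so their covariance is non-negative. Since $P_t$ is self-adjoint, this reads
$$ \Cov(\varphi,P_t\varphi)\leq\Cov(M,P_tM). $$
Now $\Cov(\s_x,P_t\s_y)=\Cov(P_{t/2}\s_x,P_{t/2}\s_y)\leq A(t)$, by the Cauchy--Schwarz inequality
and translation invariance. Hence $A(t)\geq e^{-CL-Ct/L}$ for all large $L$, and we take $L$ of order
$\sqrt t$.
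\end{proof}

\noindent{\bf Technical lemmas:} The first one is the classical spatial mixing property of the plus
phase. It is the one-sided form of condition $(\mathcal A)$ in~\cite{Louis}.

\begin{lemma}\label{spatial}
For $\beta$ large, $0\leq\mu_L(\s_0)-m\leq Ce^{-cL}$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of sites of $\La_L$ joined to $\La_L^c$ by a nearest neighbour path whose
sites, except perhaps the first, all carry the spin $-1$. Under $\mu^+$, given $\mathcal K$ and the
spins in $\mathcal K\cup\La_L^c$, the law on $\La_L\setminus\mathcal K$ is the Gibbs measure with
plus boundary condition. It dominates $\mu_L$ there. So $m\geq\mu_L(\s_0)-2\mu^+(0\in\mathcal K)$.
The last probability is at most $Ce^{-cL}$ by Peierls' argument.
\end{proof}

\begin{lemma}\label{recursion}
For all $t\geq0$ and $L\geq1$,
\begin{align}
 \rho(t)&\leq2^{|\La_L|/2}e^{-ct/L}+Ce^{-cL},\label{apriori}\\
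 \rho(2t)&\leq|\La_L|\,\rho(t)^2+e^{-ct/L}+Ce^{-cL}.\label{doubling}
\end{align}
\end{lemma}

\begin{proof}
Let $g=P^L_t\s_0$. By Theorem~\ref{gapthm}, $\|g-\mu_L(\s_0)\|_{L^2(\mu_L)}\leq e^{-ct/L}$. The most
likely configuration under $\mu_L$ is $\plus$, so $\mu_L(\plus)\geq2^{-|\La_L|}$. With
(\ref{sandwich}) and Lemma~\ref{spatial}, this gives~(\ref{apriori}).

Next, $\rho(2t)=\mathbb E[P_t\s_0(\omega^+(t))-m]$. By~(\ref{disagree}), the configurations
$\omega^+(t)$ and $\omega(t)$ differ in $\La_L$ with probability at most $|\La_L|\rho(t)$. On this
event the integrand is at most $\rho(t)$. On its complement the integrand is at most
$(g(\omega(t))-m)_+$. The function $(g-m)_+$ is increasing, and therefore
$$ \mu^+[(g-m)_+]\leq\mu_L[(g-m)_+]\leq e^{-ct/L}+\mu_L(\s_0)-m. $$
This proves~(\ref{doubling}).
\end{proof}

\section{Proof of Theorem~\ref{gapthm}}\label{sec2}

Since $\gap(L)>0$ for each $L$, we may assume that $L$ is large. We write $\La=\La_L$, $\mu=\mu_L$
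and $\D=\D_\mu$. The main step is Proposition~\ref{hardy}: a non-negative monotone function whose
Rayleigh quotient is much smaller than $1/L$ cannot be concentrated on configurations having a large
contour.
\medskip

\noindent{\bf Contours.} Let $\La^*$ be the square grid with vertex set
$\{-L-\frac12,\dots,L+\frac12\}^2$. Each site $x\in\La$ is the centre of a unit square $\square_x$
made of four edges of $\La^*$. An edge is \emph{broken} if it separates two different spins. The map
sending $\s$ to its set $\partial\s$ of broken edges is a bijection onto the subgraphs of $\La^*$
with even degrees, and
$$ \mu(\s)\propto z^{|\partial\s|},\qquad z=e^{-2\beta}. $$
A \emph{contour} is a non-empty connected subgraph $\ga$ with even degrees. Its \emph{length} $|\ga|$
is its number of edges, which is at least its number of vertices. We write $v\in\ga$ if $v$ is a
vertex of $\ga$, and $\Int\ga$ for the finite set of sites whose edge boundary is $\ga$. A subgraph
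\emph{touches} $x$ if it contains a vertex of $\square_x$. Contours have Euler circuits. So at most
$4^k$ contours of length $k$ contain a given vertex, and at most $k4^k$ have a given site in their
interior. An even subgraph with $k$ edges bounds at most $k^2$ sites.

The contours \emph{of} $\s$ are the connected components of $\partial\s$. Let $\one_\ga$ be the
indicator that $\ga$ is one of them. In that case $T_\ga\s$ is the configuration in which $\ga$ has
been erased, and $\nabla_\ga f=f-f\circ T_\ga$. The \emph{gas} on a set $\mathcal S$ of contours is
the probability measure on families of vertex-disjoint elements of $\mathcal S$ with weights
proportional to $\prod z^{|\ga|}$. Thus $\mu$ is the gas on the set of all contours. For any gas
$\pi$ and any function $g\geq0$,
\begin{equation}\label{peierls}
 \pi[\one_\ga\;g\circ T_\ga]\leq z^{|\ga|}\pi(g).
\end{equation}

Let $\ell=\lfloor(\log L)/100\rfloor$. We take $\beta_0$ so large that, for large $L$,
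\begin{equation}\label{params}
 \sum_{k\geq4}k^4(20z)^k\leq\frac12,\qquad \sum_{k\geq\ell/5}k^4(20z)^k\leq L^{-20},\qquad
 16\,\ell\,5^{7\ell}\leq L.
\end{equation}
We will also ask finitely many terms $O(z^2)$ to be smaller than absolute constants. A contour is
\emph{small} if $|\ga|\leq\ell$ and \emph{large} otherwise. Let $\Ga=\Ga(\s)$ be the union of the
large contours of $\s$. Let $n$ be the total length of $\Ga$, and $N$ the number of its contours of
length at most $7\ell$. Given $\Ga$, the other contours form the gas on the small contours which are
vertex-disjoint from $\Ga$. We denote this conditional law by $\mu_\Ga$, and its covariance by
$\Cov_\Ga$.
\medskip

\noindent{\bf Small contours.} For a weight $w\geq0$ on the vertices of $\La^*$, put
$w(\ga)=\sum_{v\in\ga}w(v)$. A function $\psi$ of a gas is \emph{carried by} $w$ if
$\one_\ga|\nabla_\ga\psi|\leq w(\ga)$ for all $\ga$. The symmetric matrix
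$G(v,v')=\sum_{\ga\ni v,v'}z^{|\ga|}$ has row sums at most $1/2$. Hence $\tilde w=(1-G)^{-1}w$
satisfies $\|\tilde w\|_p\leq2\|w\|_p$ for $p=2$ and $p=\infty$. The next lemma relies on the birth
and death dynamics of contours studied in~\cite{FFG}.

\begin{lemma}\label{gas}
Let $\pi$ be the gas on a set $\mathcal S$, and let $\psi$ be carried by $w$. For every function $g$,
$$ \Var_\pi(g)\leq2\sum_{\ga\in\mathcal S}\pi\big[\one_\ga(\nabla_\ga g)^2\big],\qquad
 |\Cov_\pi(g,\psi)|\leq\sum_{\ga\in\mathcal S}\tilde w(\ga)\,\pi\big[\one_\ga|\nabla_\ga g|\big]. $$
\end{lemma}

\begin{proof}
Let each contour present die at rate $1$, and let each $\ga\in\mathcal S$ which can be added be born
at rate $z^{|\ga|}$. The generator $\mathcal G$ of this chain is reversible for $\pi$, with Dirichlet
form $\sum_\ga\pi[\one_\ga\nabla_\ga g\,\nabla_\ga\psi]$. Let $\psi_t=e^{t\mathcal G}\psi$. For a
family $\xi$ to which $\ga$ can be added, put $d^\ga_t(\xi)=\psi_t(\xi\cup\{\ga\})-\psi_t(\xi)$. Then
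$$ \partial_td_t^\ga(\xi)=\mathcal G^\ga d_t^\ga(\xi)-d_t^\ga(\xi)-\sum_{\ga'}z^{|\ga'|}d_t^{\ga'}(\xi). $$
Here $\mathcal G^\ga$ generates the same chain on the contours disjoint from $\ga$. The sum is over
the $\ga'$ which meet $\ga$ and can be added to $\xi$. By Duhamel's formula,
$$ \|d_t^\ga\|_\infty\leq e^{-t}w(\ga)+\int_0^te^{-(t-s)}\sum_{v\in\ga}\ \sum_{\ga'\in\mathcal S,\,\ga'\ni v}
 z^{|\ga'|}\|d_s^{\ga'}\|_\infty\,ds. $$
Iterating, we find that $\psi_t$ is carried by $e^{-t(1-G)}w$. Every function is carried by some
constant weight. So all oscillations decay at least as $e^{-t/2}$, and the gap of $\mathcal G$ is at
least $1/2$. This is the first inequality. The second follows from
$\Cov_\pi(g,\psi)=\int_0^\infty\sum_\ga\pi[\one_\ga\nabla_\ga g\,\nabla_\ga\psi_t]\,dt$.
\end{proof}

We return to spin flips along lexicographic canonical paths, as in~\cite{Ma}.

\begin{lemma}\label{erase}
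For every function $f$, $\ \sum_\ga5^{-|\ga|}\mu[\one_\ga(\nabla_\ga f)^2]\leq C\D(f)$.
\end{lemma}

\begin{proof}
Go from $\s$ to $T_\ga\s$ by flipping the sites of $\Int\ga$ in lexicographic order. Let $I$ be the
set of sites still to be flipped at some stage. In each row and each column, $I$ is the intersection
of $\Int\ga$ with a half-line, the whole line or the empty set. So the edge boundary of $I$ has at
most $|\ga|$ edges. The current set of broken edges is the symmetric difference of this boundary and
$\partial\s\setminus\ga$. Hence the current configuration is at least as likely as $\s$. For a given
$\ga$ and a given stage, it determines $\s$. By the Cauchy--Schwarz inequality,
$$ \mu[\one_\ga(\nabla_\ga f)^2]\leq|\ga|^2\sum_{x\in\Int\ga}\mu[(\nabla_xf)^2]. $$
We conclude because $\sum_kk^3(4/5)^k<\infty$.
\end{proof}

\noindent{\bf The effect of a flip on $\Ga$.} Call a pair $(x,\s)$ \emph{regular} if both $\Ga$ and
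$\Ga^x=\Ga(\s^x)$ touch $x$, and \emph{critical} if exactly one of them does. Both notions are
invariant under $\s\mapsto\s^x$. A contour which does not touch $x$ is not affected by the flip, so
$\Ga^x=\Ga$ for all other pairs. Let $s_x\leq4\ell$ be the total length of the small contours of $\s$
which touch $x$, and let $r_x=s_x(\s)+s_x(\s^x)$. An edge of $\Ga\triangle\Ga^x$ lies in $\square_x$,
or in a small contour of $\s$ or $\s^x$ which touches $x$. With~(\ref{peierls}), this gives
\begin{equation}\label{change}
 |\Ga\triangle\Ga^x|\leq4+r_x,\qquad \mu_\Ga(s_x)\leq\mu_\Ga(s_x^4)=O(z^4).
\end{equation}

Suppose that $(x,\s)$ is critical and that $\Ga$ touches $x$, through a contour $\ga$. Then $\ga$ is
covered by $\square_x$ and by the at most four contours of $\s^x$ which touch $x$, all of which are
small. So $|\ga|\leq4\ell+4$, and one of these small contours has length at least $\ell/5$.
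By~(\ref{peierls}) and~(\ref{params}), for every function $W\geq0$ of $\Ga$,
\begin{equation}\label{crit}
 \sum_{(x,\s)\text{ critical}}\mu(\s)W(\s)\leq28\,\ell\,\mu[WN]+L^{-10}\mu(W).
\end{equation}
Let $\hat\mu_x(\s)=\min(\mu(\s),\mu(\s^x))$, which is at least $z^4\max(\mu(\s),\mu(\s^x))$. Since
$\Ga$ touches at most $4n$ sites, (\ref{change}) gives
\begin{equation}\label{reg}
 \sum_{(x,\s)\text{ regular}}\hat\mu_x\min(W,W^x)\leq4\mu[Wn],\qquad
 \sum_{(x,\s)\text{ regular}}\hat\mu_x\min(W,W^x)\,r_x\leq O(z^4)\,\mu[Wn].
\end{equation}
If $\mu(\s)\neq\mu(\s^x)$, then $\hat\mu_x(\s)\leq z^2(\mu(\s)+\mu(\s^x))$. Therefore
\begin{equation}\label{uphill}
 \sum_{(x,\s)\text{ regular},\ \mu(\s)\neq\mu(\s^x)}\hat\mu_x\min(W,W^x)\leq8z^2\mu[Wn].
\end{equation}
Error terms will be measured by
$$ J(W)=\sum_{x\in\La}\mu\big[|\nabla_xW|\big]+\ell\,\mu[WN]+L^{-10}\mu(W). $$

\noindent{\bf Averaging over the small contours.} Until the end of the proof of
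Proposition~\ref{hardy} we fix a monotone function $f\geq0$ and a parameter $K\in[1,\ell]$. We set
$$ u=f^2,\qquad U=\mu_\Ga(u),\qquad R=\frac1K\Big(\mu(u)+\frac{\mu[un]}L\Big)+KL\,\D(f). $$
The constants $C$ do not depend on $K$.

\begin{lemma}\label{flux}
Let $w$ be a weight depending on $\Ga$, with $\|w\|_\infty\leq16$ and $\|w\|_2^2=O(n+L)$. Then
$$ \sum_{\ga\text{ small}}\mu\big[w(\ga)\one_\ga|\nabla_\ga u|\big]\leq CR. $$
\end{lemma}

\begin{proof}
From $|\nabla_\ga u|\leq2(f\circ T_\ga)|\nabla_\ga f|+(\nabla_\ga f)^2$ we get
$$ w(\ga)|\nabla_\ga u|\leq\frac{5^{|\ga|}w(\ga)^2}{KL}\,u\circ T_\ga
 +\big(KL\,5^{-|\ga|}+w(\ga)\big)(\nabla_\ga f)^2. $$
By~(\ref{params}), $w(\ga)\leq16\ell\leq L5^{-|\ga|}$. So the second term contributes at most
$CKL\D(f)$, by Lemma~\ref{erase}. To the first term we apply~(\ref{peierls}) under $\mu_\Ga$. Since
$w(\ga)^2\leq|\ga|\sum_{v\in\ga}w(v)^2$, we have $\sum_\ga(5z)^{|\ga|}w(\ga)^2\leq\|w\|_2^2$. The
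first term thus contributes at most $\mu[u\|w\|_2^2]/(KL)$.
\end{proof}

\begin{lemma}\label{twoscale}
$J(U)\leq CR$.
\end{lemma}

\begin{proof}
Clearly $L^{-10}\mu(U)\leq R$. From $u\leq2u\circ T_\ga+2(\nabla_\ga f)^2$, (\ref{peierls}) and
Lemma~\ref{erase},
$$ \ell\,\mu[UN]=\ell\sum_{\ell<|\ga|\leq7\ell}\mu[\one_\ga u]
 \leq L^{-10}\mu(u)+C\ell\,5^{7\ell}\D(f)\leq CR. $$
By~(\ref{crit}), critical pairs then contribute at most $CR$ to $\sum_x\mu[|\nabla_xU|]$.

For regular pairs, let $\Xi_x$ be the union of $\Ga$ and of the contours touching $x$, and let
$U_x=\mu(u\,|\,\Xi_x)$. Given $\Xi_x$, the other contours form the gas on the small contours which
avoid the vertices of $\Xi_x\cup\square_x$. The flip at $x$ replaces $\Xi_x$ by
$\Xi_x\triangle\square_x$ and leaves this gas unchanged. Hence
$\nabla_xU_x=\mu(\nabla_xu\,|\,\Xi_x)$. We have
$$ |\nabla_xU|\leq|\nabla_xU_x|+|U_x-U|+|U_x-U|^x. $$
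Writing $x\sim\Ga$ when $\Ga$ touches $x$, we see that regular pairs contribute at most
$$ \mu\Big[\sum_{x\sim\Ga}|\nabla_xu|\Big]+C\mu\Big[\sum_{x\sim\Ga}|U_x-U|\Big]. $$
The first term is at most $CR$, because $|\nabla_xu|\leq u/(KL)+(KL+1)(\nabla_xf)^2$. For the second,
put $\psi=\sum_{x\sim\Ga}\operatorname{sign}(U_x-U)$, so that
$$ \sum_{x\sim\Ga}\mu_\Ga\big[|U_x-U|\big]=\Cov_\Ga(u,\psi). $$
Under $\mu_\Ga$, the function $\psi$ is carried by $w(v)=2\#\{x\sim\Ga:v\in\square_x\}$. This weight
satisfies $\|w\|_\infty\leq8$ and $\|w\|_2^2=O(n)$. Lemmas~\ref{gas} and~\ref{flux} complete the
proof.
\end{proof}

\noindent{\bf The conservation law.} Let $\theta=\tanh2\beta$, so that $0\leq1-\theta\leq2z^2$. For
a vertex $v$ of $\La^*$, denote by $\s_{sw},\s_{se},\s_{ne},\s_{nw}$ the four spins around it, and
put
$$ q_2(v)=\tfrac12(\s_{sw}\s_{nw}+\s_{se}\s_{ne})-\tfrac\theta2(\s_{sw}\s_{ne}+\s_{se}\s_{nw})-(1-\theta). $$
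Define $q_1(v)$ by exchanging the two coordinates. These quantities depend only on the broken edges
at $v$, and they vanish if there is none. Otherwise $v$ is \emph{straight} (two collinear broken
edges), a \emph{corner} (two perpendicular ones) or a \emph{crossing} (four), and the values are
$$ \begin{array}{c|cccc}
 &\text{straight, vertical}&\text{straight, horizontal}&\text{corner}&\text{crossing}\\ \hline
 q_2&2\theta&-2(1-\theta)&-(1-\theta)&-2\\
 q_1+q_2&4\theta-2&4\theta-2&-2(1-\theta)&-4
 \end{array} $$
Let $Q_i=\sum_{v\in\Ga}q_i(v)$ and $Q=Q_1+Q_2$. Let $k$ range over the $2L+2$ heights of vertices of
$\La^*$. We write $S_k$ for the sum of $q_2(v)$ over all vertices of height $k$, and $S^\Ga_k$ for
the same sum restricted to $v\in\Ga$. One may think of $S_k$ as the vertical force transmitted across
the line of height $k$. Finally, for $x=(x_1,x_2)\in\La$, put
$$ D_x=(\s_{x+e_2}-\s_{x-e_2})\Big(\s_x-\frac\theta2(\s_{x+e_1}+\s_{x-e_1})\Big). $$

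\begin{lemma}\label{ward}
The mean $\kappa=\mu(S_k)$ does not depend on $k$. Let $a_k=a_k(\s)$ satisfy $\sum_ka_k=0$, and put
$X_j=\sum_{k<j}a_k$. Then, for every function $g$,
\begin{equation}\label{wardeq}
 \mu\Big[g\sum_ka_k(S_k-\kappa)\Big]\leq2\sum_{(x,\s):\,D_x(\s)\neq0}\hat\mu_x(\s)\,
 \big|\nabla_x(gX_{x_2})(\s)\big|.
\end{equation}
\end{lemma}

\begin{proof}
If $\s_{x+e_2}\neq\s_{x-e_2}$, the conditional mean of $\s_x$ given the other spins is
$$ \tanh\big(\beta(\s_{x+e_1}+\s_{x-e_1})\big)=\frac\theta2(\s_{x+e_1}+\s_{x-e_1}). $$
So $D_x$ always has conditional mean zero, that is, $\mu(\s)D_x(\s)=-\mu(\s^x)D_x(\s^x)$. As
$|D_x|\leq4$, it follows that for every function $F$,
\begin{equation}\label{ibp}
 \mu[FD_x]=-\tfrac12\mu[D_x\nabla_xF],\qquad \mu(\s)|D_x(\s)|\leq4\hat\mu_x(\s).
\end{equation}

The expression $D_x$ vanishes at the sites of row $j$ outside $\La$, so we may sum it over the whole
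row. The terms containing $\s_{x+e_2}$ give each vertical pair between rows $j$ and $j+1$ with
coefficient $1$, and each diagonal pair between these rows with coefficient $-\theta/2$. The terms
containing $\s_{x-e_2}$ give the opposite for rows $j-1$ and $j$. Subtracting the constant $1-\theta$
per site from both groups, we obtain
$$ \sum_{x\in\La:\,x_2=j}D_x=S_{j+1/2}-S_{j-1/2}\qquad(|j|\leq L). $$
Taking expectations proves the first claim. Summation by parts gives
$\sum_ka_k(S_k-\kappa)=-\sum_xX_{x_2}D_x$, and~(\ref{wardeq}) follows from~(\ref{ibp}).
\end{proof}

The next three lemmas evaluate the left side of~(\ref{wardeq}). They deal in turn with the small
contours, the large contours and the boundary.

\begin{lemma}\label{vacuum}
For every value of $\Ga$, $\ \sum_k|\mu_\Ga(S_k)-\kappa-S_k^\Ga|\leq O(z^4)\,n+L^{-10}$.
\end{lemma}

\begin{proof}
Fix signs $\epsilon_k$ and regard $\psi=\sum_k\epsilon_kS_k$ as a function of the family of contours.
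It is additive over contours, and it is carried by the constant weight $2$. Let $\pi$ be a gas, and
$\pi'$ the gas obtained by forbidding one more contour $\ga$. Lemma~\ref{gas} with $g=\one_\ga$ gives
$$ |\pi(\psi)-\pi'(\psi)|=\frac{|\Cov_\pi(\one_\ga,\psi)|}{1-\pi(\one_\ga)}\leq8|\ga|z^{|\ga|}. $$
Start from $\mu$, and forbid one by one the contours which are large or meet $\Ga$. The mean of
$\psi$ goes from $\sum_k\epsilon_k\kappa$ to $\sum_k\epsilon_k(\mu_\Ga(S_k)-S_k^\Ga)$. The total
change is at most $O(z^4)n+L^{-10}$, whatever the signs.
\end{proof}

\begin{lemma}\label{positive}
For every function $W\geq0$ of $\Ga$, $\ \mu[Wn]\leq10\,\mu[WQ]+CJ(W)$.
\end{lemma}

\begin{proof}
Let $n_s$, $n_c$ and $n_\times$ be the numbers of straight vertices, corners and crossings of $\Ga$.
Then $n=n_s+n_c+2n_\times$. A \emph{hook} is a rectangle $B\subset\La$ of one or two sites such that
$\Ga$ contains three sides of $B$, including the two short sides if $B$ has two sites. Let $h$ be the
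number of hooks.

\emph{Hooks.} Let $\s^B$ be obtained by flipping the sites of a hook $B$. This removes at least two
more broken edges than it creates, so $\mu(\s)\leq z^2\mu(\s^B)$. Suppose that $\Ga(\s^B)$ touches no
site of $B$. Then the contour forming the hook is covered by the boundary of $B$ and at most six
small contours of $\s^B$, so its length is at most $7\ell$. There are $O(\ell N)$ hooks of this kind.
For the others we write
$$ \mu(\s)W(\s)\leq z^2\mu(\s^B)W(\s^B)+\mu(\s)|W(\s)-W(\s^B)|. $$
Given $\s^B$, there are $O(n(\s^B))$ choices for $B$. The last term is bounded by one or two single
flip gradients. Summing, we get
\begin{equation}\label{hooks}
 \mu[Wh]\leq O(z^2)\mu[Wn]+CJ(W).
\end{equation}

\emph{Crossings.} Let $v$ be a crossing which is not one of the four vertices of a hook. Along each
of the four directions from $v$, the first two vertices are straight. Indeed, the first vertex which
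is not straight has a perpendicular broken edge, and at distance one or two this edge would form a
hook with an edge at $v$. A straight vertex is obtained in this way from at most two crossings. Hence
\begin{equation}\label{crossings}
 n_\times\leq n_s/4+4h.
\end{equation}

\emph{Corners.} Let $v$ be a corner, with broken edges $vv_1$ and $vv_2$, and let $\square_x$ be the
square containing these two edges. For at most $2n_s$ corners, $v_1$ or $v_2$ is straight. For at
most $4h$ corners, $\{x\}$ is a hook. In the remaining case the two other edges of $\square_x$ are
not broken, and $v_1,v_2$ are corners. The flip at $x$ then preserves $\mu(\s)$. It reroutes the
contour through the fourth vertex of $\square_x$ without shortening it, and it makes $v_1$ a straight
vertex of $\Ga^x$. The pair $(\s^x,x)$ determines $(\s,v)$, and given $\s^x$ there are at most
$4n_s(\s^x)$ choices for $x$. Using $W\leq W^x+|\nabla_xW|$, we get
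\begin{equation}\label{corners}
 \mu[Wn_c]\leq6\mu[Wn_s]+4\mu[Wh]+J(W).
\end{equation}

By~(\ref{crossings}) and~(\ref{corners}), $\mu[Wn]\leq8\mu[Wn_s]+12\mu[Wh]+J(W)$. The table
and~(\ref{crossings}) give
$$ Q\geq2n_s-4n_\times-O(z^2)n\geq n_s-16h-O(z^2)n. $$
With~(\ref{hooks}) we obtain $\mu[WQ]\geq(\frac18-O(z^2))\mu[Wn]-CJ(W)$.
\end{proof}

The monotonicity of $f$ is used only in the next lemma. It says that the boundary cannot hold a
droplet open.

\begin{lemma}\label{wall}
For $k=\pm(L+\frac12)$, $\ \mu[U(S_k-\kappa)]\leq CR$.
\end{lemma}

\begin{proof}
By symmetry take $k=L+\frac12$. Let $w$ be the indicator of the vertices of height $k$. We have
$$ \mu[U(S_k-\kappa)]=\Cov_\mu(u,S_k)-\mu\big[\Cov_\Ga(u,S_k)\big]. $$
As $S_k$ is carried by $2w$, the last term is at most $CR$ in absolute value, by Lemmas~\ref{gas}
and~\ref{flux}. The spins above height $k$ are equal to $+1$, and therefore
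$$ S_k=-2(1-\theta)\,\#\{x\in\La:x_2=L,\ \s_x=-1\}=-2(1-\theta)\sum_\ga e(\ga)\one_\ga, $$
where $e(\ga)\leq w(\ga)$ is the number of edges of $\ga$ on the top side of $\La^*$. In particular
$S_k$ is increasing. If $u$ is decreasing, then $\Cov_\mu(u,S_k)\leq0$ by the FKG inequality.

Suppose that $u$ is increasing, and let $e(\ga)>0$. Let $E_\ga$ be the event that no broken edge
contains a vertex of $\ga$. Since $\ga$ is connected and reaches the boundary, $E_\ga$ means that all
spins around all vertices of $\ga$ are $+1$. This event is increasing. By the FKG inequality,
$$ \mu[\one_\ga\,u\circ T_\ga]=z^{|\ga|}\mu[u\one_{E_\ga}]\geq z^{|\ga|}\mu(E_\ga)\mu(u)
 =\mu(\one_\ga)\mu(u). $$
Thus $-\Cov_\mu(u,\one_\ga)\leq\mu[\one_\ga|\nabla_\ga u|]$. We use this bound and Lemma~\ref{flux}
for small contours. For large contours we use $-\Cov_\mu(u,\one_\ga)\leq z^{|\ga|}\mu(u)$
and~(\ref{params}).
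\end{proof}

\begin{prop}\label{hardy}
For all large $L$ and every monotone function $f\geq0$,
$$ \mu\big[f^2\one_{\Ga\neq\emptyset}\big]\leq\tfrac12\mu(f^2)+CL\,\D(f). $$
\end{prop}

\begin{proof}
We apply~(\ref{wardeq}) twice with $g=U$. The first choice of $X$ is a dilation of the whole box. The
second dilates only the rows occupied by $\Ga$. Each estimate also holds with the two coordinates
exchanged.
\medskip

\noindent{\bf Step 1.} Take $a_k=1$, except that $a_k=-L$ for $k=\pm(L+\frac12)$. Then
$\sum_ka_k=0$, and $X_j=j$ for $|j|\leq L$. By Lemmas~\ref{ward}, \ref{twoscale} and~\ref{wall},
$$ \mu\Big[U\sum_k(S_k-\kappa)\Big]\leq2L\,J(U)+(L+1)\sum_{k=\pm(L+1/2)}\mu[U(S_k-\kappa)]\leq CLR. $$
Lemma~\ref{vacuum} turns this into $\mu[UQ_2]\leq O(z^4)\mu[Un]+CLR$. The same bound holds for $Q_1$.
Lemma~\ref{positive} with $W=U$ now gives $\mu[Un]\leq O(z^4)\mu[Un]+CLR$. Hence
\begin{equation}\label{step1}
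 \mu[un]=\mu[Un]\leq CLR.
\end{equation}

\noindent{\bf Step 2.} Let $H$ be the set of heights of the vertices of $\Ga$, so that $|H|\leq n$.
If $\Ga\neq\emptyset$, put
$$ W=\frac Un,\qquad a_k=\frac1n\Big(\one_{k\in H}-\frac{|H|}{2L+2}\Big). $$
If $\Ga=\emptyset$, put $W=0$ and $a_k=0$. The quantity to be bounded is
$\mu[Wn]=\mu[u\one_{\Ga\neq\emptyset}]$. When $\Ga\neq\emptyset$ we have $|a_k|\leq1/n$ and, since
$|Q_2|\leq2n$,
$$ \sum_ka_kS_k^\Ga=\Big(1-\frac{|H|}{2L+2}\Big)\frac{Q_2}n\geq\frac{Q_2}n-\frac nL. $$
By Lemma~\ref{vacuum} and~(\ref{step1}), the left side of~(\ref{wardeq}) is therefore at least
\begin{equation}\label{left}
 \mu[WQ_2]-O(z^4)\mu[Wn]-CR.
\end{equation}

We turn to the right side. Here
$$ nX_j=\sum_{k\in H}\Big(\one_{k<j}-\frac{j+L+1}{2L+2}\Big), $$
and each term of the sum lies in $[-1,1]$. So $|X_j|\leq1$, and
$$ |\nabla_x(UX_j)|\leq|\nabla_xU|+\min(U,U^x)|\nabla_xX_j|. $$
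By Lemma~\ref{twoscale} the first term contributes at most $CR$. So does the second term on critical
pairs, by~(\ref{crit}). For a regular pair, the formula for $X_j$ gives
$$ |\nabla_xX_j|\leq\frac{\delta_x}{\max(n,n^x)},\qquad
 \delta_x=|H\triangle H^x|+|n-n^x|\leq3|\Ga\triangle\Ga^x|. $$
The second term is thus at most $\min(W,W^x)\delta_x$. There are three cases.
\begin{itemize}
\item If $r_x>0$, then $r_x\geq4$, and $\delta_x\leq6r_x$ by~(\ref{change}). By~(\ref{reg}), these
pairs contribute at most $O(z^4)\mu[Wn]$.
\item If $r_x=0$ and $\mu(\s)\neq\mu(\s^x)$, then $\delta_x\leq12$. By~(\ref{uphill}), these pairs
contribute at most $O(z^2)\mu[Wn]$.
\item Let $r_x=0$ and $\mu(\s)=\mu(\s^x)$. Only pairs with $D_x\neq0$ occur in~(\ref{wardeq}). So,
both before and after the flip, exactly one horizontal and one vertical edge of $\square_x$ are
broken. Since $r_x=0$, these edges belong to large contours, and $\Ga^x=\Ga\triangle\square_x$. Hence
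$n^x=n$ and $H^x=H$, that is, $\delta_x=0$.
\end{itemize}
Comparing with~(\ref{left}) and adding the two directions, we obtain
\begin{equation}\label{step2}
 \mu[WQ]\leq O(z^2)\mu[Wn]+CR.
\end{equation}

It remains to bound $J(W)$. We have $W\leq U$. For a regular pair, $n$ and $n^x$ exceed $\ell$, so
$$ |\nabla_xW|\leq|\nabla_xU|+\min(W,W^x)\,\frac{4+r_x}\ell. $$
By~(\ref{crit}) and~(\ref{reg}), $J(W)\leq CJ(U)+C\mu(u)/\ell$. This is at most $CR$ because
$K\leq\ell$. Lemma~\ref{positive} and~(\ref{step2}) now give
\begin{equation}\label{step2end}
 \mu[u\one_{\Ga\neq\emptyset}]=\mu[Wn]\leq CR.
\end{equation}

Inserting~(\ref{step1}) in the definition of $R$ gives $R\leq\mu(u)/K+CR/K+KL\D(f)$. For $K$ large it
follows that $R\leq2\mu(u)/K+2KL\D(f)$. We choose for $K$ a sufficiently large constant, which is
allowed when $L$ is large, and we conclude by~(\ref{step2end}).
\end{proof}

We can now prove the theorem.
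\medskip

\begin{proof}(Theorem~\ref{gapthm})\\
Let $f$ be monotone, and let $b$ be its conditional mean given $\Ga=\emptyset$. Lemmas~\ref{gas}
and~\ref{erase} give
$$ \mu\big[(f-b)^2\one_{\Ga=\emptyset}\big]\leq2\sum_{\ga\text{ small}}\mu\big[\one_\ga(\nabla_\ga f)^2\big]
 \leq C5^\ell\D(f)\leq CL\,\D(f). $$
The functions $(f-b)_+$ and $(f-b)_-$ are monotone and non-negative, and their gradients are bounded
by those of $f$. Proposition~\ref{hardy}, applied to both, gives
$$ \mu\big[(f-b)^2\one_{\Ga\neq\emptyset}\big]\leq\tfrac12\mu\big[(f-b)^2\big]+CL\,\D(f). $$
Hence $\Var_\mu(f)\leq\mu[(f-b)^2]\leq CL\,\D(f)$ for every monotone $f$. By attractivity $P^L_tf$ is
again monotone, so $\Var_\mu(P^L_tf)\leq e^{-2ct/L}\Var_\mu(f)$. Monotone functions span the space of
all functions, and therefore $\gap(L)\geq c/L$.

The upper bound follows from Proposition~\ref{test}, applied with $\lfloor L/2\rfloor$ in place of
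$L$.
\end{proof}

\begin{proof}(Proposition~\ref{test})\\
As in~\cite{BM}, the test function favours a macroscopic droplet. Here $\mu=\mu_{L'}$ with
$L'\geq2L$, while $\ell=\lfloor(\log L)/100\rfloor$ is unchanged. The bounds~(\ref{peierls})
and~(\ref{change}), and the description of critical pairs, do not depend on the box. Let $\tau$ be
the configuration obtained from $\s$ by erasing its small contours, and put
$$ V=\#\{x\in\La_L:\tau_x=-1\},\qquad \varphi=e^{\alpha V/L}. $$
The constant $\alpha=\alpha(\beta)$ is chosen below. We have $1\leq\varphi\leq e^{9\alpha L}$, and
$\varphi$ is a function of $\Ga$. The product $\tau_x\s_x$ is determined by the small contours having
$x$ in their interior. So $\varphi$ is also a function of the spins in $\La_{2L}$, and this function
does not depend on $L'$.

\emph{The variance.} By~(\ref{peierls}) and~(\ref{params}), with probability at least $1/2$ no large
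contour has a site of $\La_L$ in its interior. So $\mu(\varphi=1)\geq1/2$. The edge boundary of
$\La_L$ is a contour of $\s$ with probability at least $e^{-C_1L}$, where $C_1=C_1(\beta)$, because
it suffices to prescribe $O(L)$ spins. Given this event the other contours form a gas, and the same
union bound shows that $V=|\La_L|\geq4L^2$ with conditional probability at least $1/2$. With
$\alpha=C_1$ we get $\mu(\varphi^2)\geq4$ for large $L$. Therefore
$$ \Var_\mu(\varphi)\geq\mu(\varphi=1)\,\mu[(\varphi-1)^2]\geq\tfrac18\mu(\varphi^2)\geq\tfrac18. $$

\emph{The Dirichlet form.} By~(\ref{change}), $|\nabla_xV|\leq(4+r_x)^2\leq L$, and so
$$ |\nabla_x\varphi|\leq CL^{-1}(4+r_x)^2\min(\varphi,\varphi^x). $$
Only regular and critical pairs with $x\in\La_{2L}$ contribute. In a critical pair, one of the two
configurations has a small contour of length at least $\ell/5$ touching $x$. We evaluate the pair at
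this configuration and condition on $\Ga$. By~(\ref{params}), critical pairs contribute at most
$CL^{-2}\mu(\varphi^2)$. By the symmetry $\s\mapsto\s^x$ and~(\ref{change}), regular pairs contribute
at most
$$ CL^{-2}\sum_{x\in\La_{2L}}\mu\big[\varphi^2\one_{x\sim\Ga}(1+s_x^4)\big]\leq CL^{-2}\mu[\varphi^2n'], $$
where $n'$ is the total length of the large contours touching a site of $\La_{2L}$. Summing over the
possible families of such contours gives
$$ \mu(e^{n'})\leq\exp\Big(O(L^2)\sum_{k>\ell}(4ez)^k\Big)\leq2. $$
Since $n'\leq e^{n'/2}$, we get $\mu[n'\one_{n'>40\alpha L}]\leq2e^{-20\alpha L}$. Hence
$\mu[\varphi^2n']\leq40\alpha L\,\mu(\varphi^2)+2$. Altogether,
$\D_\mu(\varphi)\leq CL^{-1}\mu(\varphi^2)\leq CL^{-1}\Var_\mu(\varphi)$.
\end{proof}

\end{document}
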